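\documentclass[12pt]{amsart}
\usepackage{amssymb,times}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title[Einstein metrics and hyperbolic summands]{Einstein metrics and
connected sums with hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if $Y$ is a closed oriented four--manifold other than a homotopy
sphere, and $Z$ is a closed hyperbolic four--manifold of large enough
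injectivity radius, then no smooth structure on $Z\# Y$ supports an Einstein
metric. This gives spin manifolds of signature zero without Einstein metrics
which satisfy the Hitchin--Thorpe, simplicial volume and entropy inequalities
strictly. The obstruction comes from a gap theorem, valid in every dimension, for
the volumes of Einstein manifolds dominating a hyperbolic manifold. In higher
dimensions this theorem distinguishes between smooth structures.
\end{abstract}

\maketitle

\section{Introduction}

The standard way to show that a closed oriented $4$--manifold $M$ has no Einstein
metric is to show that it violates a numerical inequality, or that it attains
equality without having the required geometry. The prototype is the
Hitchin--Thorpe inequality $e(M)\geq\frac32|\sigma(M)|$ between the Euler
characteristic and the signature~\cite{Hi}. It can be improved by terms
involving the simplicial volume or the minimal volume entropy~\cite{Gr,K2}. For
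manifolds dominating a hyperbolic one, Besson--Courtois--Gallot~\cite{BCG} and
Sambusetti~\cite{S} obtained the following sharp form.

\begin{thm}\label{t:BCG}
Let $f\colon M\to Z$ be a map of degree $d\neq0$ from a closed oriented Einstein
$4$--manifold to a closed oriented hyperbolic $4$--manifold. Then
\begin{equation}\label{eq:BCG}
e(M)-\tfrac32|\sigma(M)|\geq |d|\,e(Z)\ ,
\end{equation}
and in the case of equality $f$ is homotopic to a covering.
\end{thm}

A second family of inequalities comes from Seiberg--Witten theory, beginning with
LeBrun~\cite{L}. These depend on the smooth structure, as Kotschick~\cite{K}
showed. Braungardt and Kotschick~\cite{BK} used them to find simply connected
manifolds with arbitrarily many smooth structures which carry Einstein metrics,
and infinitely many which do not. The ratios $|\sigma|/e$ of their examples are
dense in $[\frac13,\frac12]$, and their method gives nothing near signature zero.

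There has been much recent progress on existence. For instance, every connected
sum of copies of $S^2\times S^2$ is now known to be Einstein~\cite{BL,CS}; see
also~\cite{O}, and the survey~\cite{L2} for background. This makes it natural to
ask whether anything obstructs Einstein metrics once all these inequalities hold
strictly. We show that something does: equality in~\eqref{eq:BCG} is followed by
arbitrarily long gaps.

\begin{thm}\label{t:main}
For every $k$ there is an $R$ with the following property. Let $Z$ be a closed
oriented hyperbolic $4$--manifold of injectivity radius at least $R$, and let
$f\colon M\to Z$ be a map of degree $d\neq0$ from a closed oriented
$4$--manifold with
$$
e(M)-\tfrac32|\sigma(M)|\leq |d|\,e(Z)+k\ .
$$
If $M$ admits an Einstein metric, then $f$ is homotopic to a covering.
\end{thm}

\begin{cor}\label{c:sum}
Let $Y$ be a closed oriented smooth $4$--manifold which is not a homotopy sphere.
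If the injectivity radius of $Z$ exceeds a constant depending only on
$2e(Y)-3|\sigma(Y)|$, then no smooth manifold homotopy equivalent to $Z\# Y$
admits an Einstein metric.
\end{cor}

Theorem~\ref{t:BCG} gives this conclusion only when $2e(Y)-3|\sigma(Y)|\leq4$.
Corollary~\ref{c:sum} applies, for example, to $Z\# j(S^2\times S^2)$ for any
fixed $j\geq1$, although both $Z$ and $j(S^2\times S^2)$ are Einstein. As far as
we know, no obstruction was available for these manifolds; see
Section~\ref{s:ex}. By residual finiteness, every closed hyperbolic manifold has
finite covers of arbitrarily large injectivity radius.

Theorem~\ref{t:main} is deduced from a statement about volumes. Call an Einstein
metric on an $n$--manifold \emph{normalized} if $\Ric=-(n-1)g$.

\begin{thm}\label{t:vol}
For every $n\geq4$ and every $V$ there is an $R$ with the following property. Let
$f\colon M\to Z$ be a map of degree $d\neq0$ between closed oriented
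$n$--manifolds, where $Z$ is hyperbolic of injectivity radius at least $R$ and
$M$ carries a normalized Einstein metric. If
$$
\Vol(M)\leq |d|\Vol(Z)+V\ ,
$$
then $M$ is hyperbolic and $f$ is homotopic to a Riemannian covering.
\end{thm}

No bound on the curvature, diameter or injectivity radius of $M$ is assumed. The
case $V=0$ is contained in~\cite{BCG}. The closest earlier result is due to
Bessi\`eres--Besson--Courtois--Gallot~\cite{BBCG}. For maps of degree one, and
assuming only a lower Ricci bound, they obtain a diffeomorphism when the excess
volume is \emph{small} in terms of the diameter of $Z$. For a different stability
result for the entropy inequality see Song~\cite{So}. In Theorem~\ref{t:vol} the
excess may be as large as we please. It cannot be replaced by a fixed fraction of
$\Vol(Z)$, because of the examples of Fine--Premoselli~\cite{FP}; see
Remark~\ref{r:FP}.

We should say clearly what is not proved here. Our examples have large
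fundamental groups, and in dimension four the new obstruction is homotopy
invariant. We do not decide whether the simply connected results of~\cite{BK}
extend to signature zero. The constant $R$ comes from a compactness argument and
is not explicit.

In Section~\ref{s:bar} we construct a smooth version of the natural map
of~\cite{BCG}, and show that it is almost a local isometry wherever it almost
preserves volume. If the excess volume is bounded, this makes $M$ look like a
covering of $Z$ away from boundedly many holes. In Section~\ref{s:ends} we show
that an isolated hole can only be filled by an almost hyperbolic ball. That
argument is modelled on the rigidity of asymptotically hyperbolic Einstein
manifolds with round conformal infinity, due to Qing~\cite{Q}, in the form given
by Dutta--Javaheri~\cite{DJ} and Li--Qing--Shi~\cite{LQS}. We cannot quote their
theorems, because nothing is known in advance about the inside of a hole. The
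main theorems are proved in Section~\ref{s:proof}. Section~\ref{s:ex} contains
examples, including an application to exotic smooth structures.

Throughout, $n\geq4$ and $m=n-1$, and $M$ and $Z$ are connected. We write $g_0$
for hyperbolic metrics and $V(t)$ for the volume of a ball of radius $t$ in
$\HH^n$.

\section{The barycentre map of an Einstein manifold}\label{s:bar}

Let $(M,g)$ be a closed oriented normalized Einstein manifold, and let
$f\colon M\to Z=\Gamma\backslash\HH^n$ have degree $d>0$. The group
$\Gamma'=f_*\pi_1(M)$ has finite index in $\Gamma$. Let $\hat M\to M$ be the
covering corresponding to $\ker f_*$, with deck group $\Gamma'$. Constants in
this section depend only on $n$ unless stated otherwise.

We shall take barycentres of harmonic measures in the sense of Garnett~\cite{Ga}.
Harmonic functions are used in a related way in~\cite{LW}. Their advantage for us
is that they satisfy elliptic estimates. We need the sharp form of Yau's gradient
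estimate, due to Li--Wang~\cite{LiW}: a positive harmonic function $u$ on a
complete $n$--manifold with $\Ric\geq-m$ satisfies $|d\log u|\leq m$.

\begin{lem}\label{l:harm}
There is a $\Gamma'$--equivariant family of probability measures $\mu_x$ on
$\partial\HH^n$, $x\in\hat M$, without atoms, such that
$x\mapsto\int\varphi\,d\mu_x$ is harmonic for every continuous $\varphi$. The
differential of this function at $x$ is $\int\varphi\,\theta_x\,d\mu_x$, for a
Borel map $\theta_x\colon\partial\HH^n\to T_x^*\hat M$ with $|\theta_x|\leq m$.
\end{lem}
\begin{proof}
Let $\hat f\colon\hat M\to\HH^n$ be a smooth equivariant map, $\lambda_z$ the
visual measure at $z\in\HH^n$, and $p_t$ the heat kernel of $\hat M$. The
probability measures
$$
\mu^T_x=\frac1T\int_0^T\!\!\int_{\hat M}p_t(x,y)\,\lambda_{\hat f(y)}\,dy\,dt
$$
are equivariant. If $|\varphi|\leq1$, then $u^T(x)=\int\varphi\,d\mu^T_x$
satisfies $|u^T|\leq1$ and $|\Delta u^T|\leq2/T$. By elliptic estimates and a
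diagonal argument, a subsequence converges as $T\to\infty$ to an equivariant
harmonic family $\mu_x$. The gradient estimate, applied for $\varphi\geq0$, and
the Radon--Nikodym theorem give $\theta_x$. We also get
$\mu_y\leq e^{m\dist(x,y)}\mu_x$.

The mass of the largest atom of $\mu_x$ is therefore a continuous function on
$M$. Suppose its maximum $a$ is positive, and is attained by an atom
$\xi$. The harmonic function $x\mapsto\mu_x(\{\xi\})$ attains its maximum, so it
is constant. By equivariance every point of the infinite orbit $\Gamma'\xi$ then
has mass $a$, which is impossible.
\end{proof}

Let $B_\xi$ be the Busemann function of $\xi\in\partial\HH^n$, so that
$\nabla dB_\xi=g_0-dB_\xi\otimes dB_\xi$. Since $\mu_x$ has no atoms, the function
$z\mapsto\int B_\xi(z)\,d\mu_x(\xi)$ is proper and has positive definite Hessian.
Let $F(x)$ be its minimum point. It is characterized by
\begin{equation}\label{eq:bar}
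\int\nabla B_\xi(F(x))\,d\mu_x(\xi)=0\ .
\end{equation}
The map $F$ is smooth and equivariant, and descends to a map $F\colon M\to Z$
homotopic to $f$. Define a symmetric endomorphism of $T_{F(x)}\HH^n$ of trace one
by $H=\int\nabla B_\xi\otimes dB_\xi\,d\mu_x$. The following is the computation
of~\cite{BCG}.

\begin{lem}\label{l:jac}
We have $|\Jac F|\leq1$. There are constants $c_0<1$ and $C$ such that wherever
$\Jac F\geq c_0$ we have $H\leq\frac13$ and
\begin{equation}\label{eq:quad}
|H-\tfrac1n|^2+|F^*g_0-g|^2\leq C(1-\Jac F)\ .
\end{equation}
\end{lem}
\begin{proof}
Differentiating~\eqref{eq:bar} gives
\begin{equation}\label{eq:dF}
(1-H)\,dF=-\int\nabla B_\xi\otimes\theta_x\,d\mu_x\ .
\end{equation}
Put $H'=m^{-2}\int\theta_x\otimes\theta_x\,d\mu_x$, so that $\tr H'\leq1$. By the
Cauchy--Schwarz inequality the right--hand side of~\eqref{eq:dF} equals
$mH^{1/2}OH'^{1/2}$ for a linear map $O$ of norm at most one. Hence
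$$
|\Jac F|=\left(\frac{m^n}{n^{n/2}}\,\frac{\det H^{1/2}}{\det(1-H)}\right)
\cdot|\det O|\cdot\left(n^{n/2}\det H'^{1/2}\right)\ .
$$
By~\cite[Appendix~B]{BCG} the first factor is at most $1-A|H-\frac1n|^2$, for
some $A>0$. After decreasing $A$, the second is at most $1-A|O^*O-1|$ and the
third is at most $1-A|H'-\frac1n|^2$. Thus each factor lies between $|\Jac F|$
and $1$. If $H$ and $H'$ equal $\frac1n$, then $dF=O$. The claims follow.
\end{proof}

We call the non--negative measure $\nu=(1-\Jac F)\,dv_g$ the \emph{defect}. Its
total mass is
\begin{equation}\label{eq:mass}
\nu(M)=\Vol(M)-d\Vol(Z)\ .
\end{equation}
If this vanishes, then $F$ is a Riemannian covering by~\eqref{eq:quad}. The next
proposition is a local and quantitative version of this observation.

\begin{prop}\label{p:reg}
There are positive constants $v_0$, $C$, $C_j$, and for every $\eta>0$ there is an
$\eps>0$, with the following property. Suppose that $\inj(Z)\geq n$ and
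$$
\nu(B_1(x))\leq\eps\Vol B_1(x)\ .
$$
Then $\Vol B_1(x)\geq v_0$. On $B_{1/10}(x)$ we have $\Jac F>0$, and
$h=g-F^*g_0$ satisfies
$$
|h|^2\leq C(1-\Jac F)\ ,\qquad\|h\|_{C^5}\leq\eta\ ,\qquad
|\nabla^jh|\leq C_j\ \text{ for all } j\ .
$$
Here norms and derivatives are taken with respect to $F^*g_0$.
\end{prop}
\begin{proof}
By the Bishop--Gromov inequality, for $y\in B_{1/2}(x)$ and $s\leq\frac12$ the
mean of $1-\Jac F$ over $B_s(y)$ is at most $C(s)\eps$.

We first bound $dF$. Where $H\leq\frac12$ we have $|dF|\leq2m$
by~\eqref{eq:dF}, and hence $|\nabla H|\leq C$ by Lemma~\ref{l:harm}. So there is
a $\delta>0$ such that $H\leq\frac13$ at a point implies $H\leq\frac12$ on the
$\delta$--ball around it. For small $\eps$, every $\delta$--ball centred in
$B_{1/2}(x)$ contains a point with $\Jac F\geq c_0$. Thus $H\leq\frac12$ and
$|dF|\leq2m$ on all of $B_{1/2}(x)$. In particular, $F$ sends loops at $x$ of
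length at most $\frac12$ to loops of length at most $m$, and these are
contractible in $Z$. Therefore $B_{1/4}(x)$ lifts to $\hat M$, and we identify it
with a lift.

Next we bound the geometry of $M$. There is a $\kappa>0$ for which the following
holds on manifolds with $|\Ric|\leq m$. If $s\leq\kappa$, and
$v\colon B_s(y)\to\R^n$ is harmonic with $|dv|\leq n$, and the mean of
$|dv\,dv^*-1|$ is at most $\kappa$, then the harmonic radius at $y$ is at least
$\kappa s$. Indeed, by Bochner's formula $v$ is a splitting map on a smaller
ball. That ball is then Gromov--Hausdorff close to a Euclidean one by
Cheeger--Colding~\cite{CC}, and the theorems of Colding~\cite{Co} and
Anderson~\cite{A} apply; compare~\cite[Section~1]{CN}.

For $y\in B_{1/8}(x)$ we apply this to the harmonic map
$$
v(x')=-\frac nm\int\nabla B_\xi(F(y))\,d\mu_{x'}(\xi)\ \in\ T_{F(y)}\HH^n\ ,
$$
which satisfies $|dv|\leq n$. By~\eqref{eq:dF}, on $B_s(y)$ its differential
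agrees with $\frac nm(1-H)\,dF$ up to parallel transport and an error $O(s)$.
By~\eqref{eq:quad} the latter map is close to an isometry wherever $\Jac F$ is
close to one. Choosing first $s$ and then $\eps$ small, we obtain a lower bound
for the harmonic radius on $B_{1/8}(x)$. This gives $v_0$. Since $g$ is Einstein,
it also gives bounds for the curvature and all its derivatives.

All derivatives of $\int B_\xi(z)\,d\mu_{x'}$ of positive order in $z$ are
bounded harmonic functions of $x'$, so their derivatives in $x'$ are bounded as
well. As $1-H\geq\frac12$, implicit differentiation of~\eqref{eq:bar} bounds all
derivatives of $F$ on $B_{1/9}(x)$. The function $1-\Jac F$ now has bounded
gradient and small mean, so it is uniformly small there. The estimates for $h$
follow from~\eqref{eq:quad} and interpolation.
\end{proof}

\section{Filling in almost hyperbolic ends}\label{s:ends}

Let $r$ be the distance from a fixed origin in $\HH^n$. Write $B_T=\{r<T\}$ and
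$E_D=\{r>D\}$, and fix $\alpha=\frac12$ and $p=2n$. On a hyperbolic manifold let
$L=\Delta_L+2m$, where $\Delta_L$ is the Lichnerowicz Laplacian. Explicitly,
$L=\nabla^*\nabla-2$ on trace--free symmetric two--tensors, and
$L=\nabla^*\nabla+2m$ on multiples of $g_0$.

We use the following cases of Lee's isomorphism theorems on
$\HH^n$~\cite[Theorem~C, Proposition~D and Chapter~5]{Lee}. The operator
$\nabla^*\nabla+m$ on vector fields is an isomorphism $W^{j+2,p}\to W^{j,p}$. The
operator $L$ is an isomorphism $W^{2,p}\to L^p$, and also
$C^{2,\alpha}_\delta\to C^{0,\alpha}_\delta$ for $0<\delta<m$, where the subscript
means decay like $e^{-\delta r}$.

We recall the standard harmonic map gauge, compare~\cite{GL}. Let $X$ be complete
hyperbolic with $\inj(X)\geq1$, and let $g$ be a metric with
$\|g-g_0\|_{C^5}\leq\eta$. The linearization of the harmonic map equation at the
identity is $\nabla^*\nabla+m$. By the maximum principle and Schauder estimates,
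its inverse on H\"older spaces is bounded in terms of $n$. So for $\eta$ small in
terms of $n$, the implicit function theorem gives a harmonic diffeomorphism
$\Phi\colon(X,g)\to(X,g_0)$ near the identity. The tensor $q=\Phi_*g-g_0$ has
$\|q\|_{C^{2,\alpha}}\leq C\eta$ and satisfies
\begin{equation}\label{eq:gauge}
Lq-Q(q)=2\,\Phi_*(\Ric_g+mg)\ .
\end{equation}
Here $Q(q)$ is a sum of contractions of $q\otimes\nabla^2q$,
$\nabla q\otimes\nabla q$ and $q\otimes q$, with coefficients depending smoothly
on $q$. If $X=\HH^n$ and $g-g_0$ is small in $W^{7,p}$, we can apply the implicit
function theorem in Sobolev spaces. Then $q\in W^{2,p}$, and
$\dist(\Phi(y),y)\to0$ at infinity.

The first consequence is a uniform version of Koiso's rigidity
theorem~\cite{Koi}; compare also~\cite{HJ}.

\begin{lem}\label{l:koiso}
There is an $\eta=\eta(n)>0$ such that on a closed hyperbolic manifold of
injectivity radius at least one, every normalized Einstein metric $g$ with
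$\|g-g_0\|_{C^5}\leq\eta$ is isometric to $g_0$.
\end{lem}
\begin{proof}
Koiso's Weitzenb\"ock formula gives $\|\nabla q\|_2^2\geq n\|q\|_2^2$ for
trace--free $q$. Hence $\langle Lq,q\rangle\geq c\|q\|^2_{W^{1,2}}$ for all $q$,
with $c=c(n)>0$. One integration by parts gives
$|\langle Q(q),q\rangle|\leq C\eta\|q\|^2_{W^{1,2}}$. So~\eqref{eq:gauge} forces
$q=0$ if $\eta$ is small.
\end{proof}

We fix this $\eta$ from now on, and take it small enough that $\eta$--close
metrics are $2$--bilipschitz. The second consequence is that square integrable
perturbations of a hyperbolic end decay exponentially. What matters below is that
the exponent is larger than two.

\begin{lem}\label{l:decay}
Let $g=g_0+h$ be a normalized Einstein metric on $E_D$, where $h\in L^2$ and each
$\nabla^jh$ is bounded. Then $h$ tends to zero at infinity with all derivatives.
For some $D'$ there is an embedding $\Psi\colon\bar E_{D'}\to E_D$ with
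$\dist(\Psi(y),y)\to0$ at infinity, such that $\Psi^*g-g_0$ is $O(e^{-5r/2})$ in
$C^2$.
\end{lem}
\begin{proof}
Interpolation on unit balls gives $\|h\|_{C^j}\leq C_j\|h\|_{L^2}^{1/n}$. This
proves the first claim, and shows that $h\in W^{j,p}$ for all $j$. Cutting off
$h$ far out, we obtain a metric $g'$ on $\HH^n$ which equals $g$ outside a compact
set and is arbitrarily close to $g_0$ in $W^{7,p}$. Apply the gauge construction
to $g'$. The right--hand side of~\eqref{eq:gauge} then has compact support.

Write $Q(q)=Aq$, where $A$ is a linear second order operator whose coefficients
are small in $C^{0,\alpha}$. As $\frac52<m$, the operator $L-A$ is an isomorphism
both $W^{2,p}\to L^p$ and $C^{2,\alpha}_{5/2}\to C^{0,\alpha}_{5/2}$. Since
$C^{2,\alpha}_{5/2}\subset W^{2,p}$, the solution of~\eqref{eq:gauge} provided by
the second isomorphism must be $q$. We take $\Psi=\Phi^{-1}$.
\end{proof}

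The next lemma is the main step. It says that an end of this kind forces maximal
volume at all nearby points, whatever is attached to its inner boundary. The idea
of combining Laplacian comparison with the Yamabe constant of the sphere at
infinity is from~\cite{DJ,LQS}. We give an integral version which takes place
entirely on the end.

\begin{lem}\label{l:vol}
Let $g$ be a metric on $\bar E_D$ such that $g-g_0$ is $O(e^{-5r/2})$ in $C^1$.
Let $(M_i,g_i)$ be complete $n$--manifolds with $\Ric\geq-m$. Let
$\sigma_i\colon\{D\leq r\leq T_i\}\to M_i$ be embeddings, with $T_i\to\infty$, such
that $\sigma_i^*g_i\to g$ smoothly on compact sets. If $x_i\in M_i$ stays at
bounded distance from $\sigma_i(\{r=D\})$, then $\Vol B_t(x_i)\to V(t)$ for every
$t>0$.
\end{lem}
\begin{proof}
It suffices to prove this along a subsequence. So we may assume that the
functions $\dist(x_i,\sigma_i(\cdot))$ converge locally uniformly to a function
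$u$, which is $1$--Lipschitz for $g$. Constants may now depend on the sequence.

\emph{Step 1: the function $u$.} We have $|dr|_g=1+O(e^{-5r/2})$. So a path in
$\bar E_D$ has length at least the difference of the values of $r$ at its ends,
minus a constant, and radial paths attain this bound up to a constant. A path
from $\sigma_i(\{r=D\})$ to $\sigma_i(y)$ has a final segment in the annulus
$\sigma_i(\{D\leq r\leq3r(y)\})$ which starts on one of its two boundary spheres.
It follows that
$$
\phi=r-u\quad\text{is bounded.}
$$
Increase $D$ so that $u>1$ on $\bar E_D$. Laplacian comparison passes to the
limit, and gives
\begin{equation}\label{eq:lap}
\Delta_gu\leq m\coth u
\end{equation}
in the weak sense.

Follow a minimizing geodesic from $\sigma_i(y)$ back towards $x_i$. It cannot
escape outwards, because $\phi$ is bounded, so it reaches $\{r=D\}$. In the limit
we obtain a unit speed $g$--geodesic $\gamma$ from $\{r=D\}$ to $y$ along which
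$u$ increases at unit rate. We use $u$ as its parameter. If $u$ is differentiable
at $y$, then $\nabla u=\dot\gamma$ there. In particular $|du|_g=1$ almost
everywhere.

\emph{Step 2: angular momentum.} Along $\gamma$ we have
$$
\ddot r=\coth r\,(1-\dot r^2)+O(e^{-5r/2})\ .
$$
Hence the derivative of $\sinh^2r\,(1-\dot r^2)$ is $O(e^{-r/2})$. This is
integrable along $\gamma$, uniformly in $y$, because $r-u$ is bounded. Therefore
$1-\dot r^2=O(e^{-2r})$. Far out $\dot r$ cannot change sign, and it is positive,
again because $r-u$ is bounded. Since $\partial_ru=\dot r+O(e^{-5r/2})$, we
conclude that
\begin{equation}\label{eq:phir}
\phi_r=O(e^{-2r})
\end{equation}
almost everywhere. In polar coordinates $(r,\xi)$, the functions $\phi(r,\cdot)$
thus converge uniformly to a function $\beta$ on the unit sphere $S^m$. Let
$\nabla'$ be the gradient on $S^m$. The equation $|du|_g=1$ reads
$(1-\phi_r)^2+\sinh^{-2}r\,|\nabla'\phi|^2=1+O(e^{-5r/2})$, and so
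\begin{equation}\label{eq:eik}
\phi_r=2e^{-2r}|\nabla'\phi|^2+O(e^{-5r/2})\ .
\end{equation}

\emph{Step 3: integration.} Let $\chi(r)\geq0$ be a cutoff function which equals
one on $[T,2T]$, has support in $[T-1,2T+1]$, and has $|\chi'|\leq2$.
Test~\eqref{eq:lap} with $\chi\,e^{-(m-2)u}$. Since $|du|_g=1$, we get
$$
\int e^{-(m-2)u}\bigl[(m-2)\chi-\chi'\langle dr,du\rangle_g-m\chi\coth u\bigr]
\,dv_g\leq0\ .
$$
Put $a(r)=e^{-(m-2)r}\sinh^mr=2^{-m}e^{2r}(1+O(e^{-2r}))$. Replacing $g$ by $g_0$
changes the integrand with respect to $dr\,d\xi$ by $O(e^{-r/2})$. Hence, as
$T\to\infty$,
$$
\iint a\,e^{(m-2)\phi}\bigl[(m-2)\chi-\chi'+\chi'\phi_r-m\chi\coth u\bigr]
\,dr\,d\xi\leq O(1)\ .
$$
We integrate the term $-\chi'$ by parts in $r$, using $a'/a=m\coth r-(m-2)$. The
term $\chi'\phi_r$ contributes $O(1)$ by~\eqref{eq:phir}. The result is
$$
\iint\chi\,a\,e^{(m-2)\phi}\bigl[m(\coth r-\coth u)+(m-2)\phi_r\bigr]
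\,dr\,d\xi\leq O(1)\ .
$$
Now $\coth r-\coth u=2e^{-2r}(1-e^{2\phi})+O(e^{-4r})$. Inserting this
and~\eqref{eq:eik}, and putting $w=e^{(m-2)\phi/2}$, we obtain
\begin{equation}\label{eq:yam}
\int\chi(r)\int_{S^m}\Bigl(\frac4{m(m-2)}|\nabla'w|^2+w^2-w^{\frac{2m}{m-2}}\Bigr)
\,d\xi\,dr\leq O(1)\ .
\end{equation}

\emph{Step 4: the Sobolev inequality.} Let $\omega=\Vol(S^m)$. The sharp Sobolev
inequality on the sphere~\cite{Au} is
$$
\int_{S^m}\Bigl(\frac4{m(m-2)}|\nabla'w|^2+w^2\Bigr)\geq
\omega^{\frac2m}\Bigl(\int_{S^m}w^{\frac{2m}{m-2}}\Bigr)^{\frac{m-2}m}\ .
$$
As $r\to\infty$, the last integral converges to $I=\int_{S^m}e^{m\beta}>0$.
Dividing~\eqref{eq:yam} by $T$ and letting $T\to\infty$ gives
$\omega^{2/m}I^{(m-2)/m}\leq I$, that is, $I\geq\omega$.

For large $s$, the set $\{u<s\}$ is bounded on the outside by
$r=s+\beta(\xi)+o(1)$. Therefore $\Vol_g\{u<s\}/V(s)\to I/\omega\geq1$ as
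$s\to\infty$. By the Bishop--Gromov inequality in $M_i$, for $s\geq t$ we have
$$
1\ \geq\ \limsup_i\frac{\Vol B_t(x_i)}{V(t)}\ \geq\
\liminf_i\frac{\Vol B_t(x_i)}{V(t)}\ \geq\ \frac{\Vol_g\{u<s\}}{V(s)}\ .
$$
Letting $s\to\infty$ finishes the proof.
\end{proof}

We also need to control how such an end can sit inside $\HH^n$.

\begin{lem}\label{l:isom}
Let $\psi\colon\bar E_D\to\HH^n$ be an immersion such that $\psi^*g_0-g_0$ is
$O(e^{-5r/2})$ in $C^1$. Then there is an isometry $\Lambda_\infty$ of $\HH^n$
with $\dist(\psi(y),\Lambda_\infty(y))\to0$ at infinity.
\end{lem}
\begin{proof}
Let $\Lambda_y$ be the isometry which sends $y$ to $\psi(y)$, and whose
differential at $y$ is the orthogonal part of $d\psi_y$. The hypothesis gives
$\nabla d\psi=O(e^{-5r/2})$. So when $y$ moves with unit speed,
$\Lambda_y^{-1}\dot\Lambda_y$ is a Killing field whose $1$--jet at $y$ is
$O(e^{-5r/2})$. Over a distance $t$, the $1$--jet of a Killing field on $\HH^n$
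grows by a factor of at most $Ce^t$. The $1$--jet at the origin is therefore
$O(e^{-3r/2})$.

It follows that $\Lambda_y$ converges along every ray. The limit $\Lambda_\infty$
does not depend on the ray, because the sphere of radius $r$ has intrinsic
diameter $O(e^r)$. Finally, evaluating these Killing fields at $y$ and
integrating along the ray from $y$ to infinity gives
$\dist(\Lambda_y(y),\Lambda_\infty(y))=O(e^{-5r/2})$.
\end{proof}

Let $(M,g)$ be a Riemannian manifold. We say that an embedding
$\sigma\colon B_T\cap E_D\to M$ is \emph{fillable} if there is a local
diffeomorphism $\tau\colon B_T\to M$ which agrees with $\sigma$ outside a compact
subset of $B_T$ and satisfies $\|\tau^*g-g_0\|_{C^5}\leq\eta$.

\begin{prop}\label{p:fill}
Let $(M_i,g_i)$ be complete normalized Einstein manifolds, and let
$\sigma_i\colon B_{T_i}\cap E_D\to M_i$ be embeddings, with $T_i\to\infty$.
Suppose that $h_i=\sigma_i^*g_i-g_0$ satisfies $\|h_i\|_{C^5}\leq\eta$, and is
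bounded in $L^2$ and in each $C^j$ independently of $i$. Then infinitely many of
the $\sigma_i$ are fillable.
\end{prop}
\begin{proof}
After passing to a subsequence, $\sigma_i^*g_i$ converges smoothly on compact
sets to a metric $g$ on $E_D$ as in Lemma~\ref{l:decay}. Let $\Psi$ be given by
that lemma, and fix $y_0\in E_D$. Apply Lemma~\ref{l:vol} to the embeddings
$\sigma_i\circ\Psi$. It shows that $\Vol B_t(x_i)\to V(t)$ for every $t$, and for
every sequence $x_i$ at bounded distance from $\sigma_i(y_0)$.

By the Bishop--Gromov inequality and Anderson's theorem~\cite{A}, the harmonic
radius is then bounded below on every ball of fixed radius around
$\sigma_i(y_0)$. So a subsequence of $(M_i,\sigma_i(y_0))$ converges smoothly to a
complete normalized Einstein manifold. Its balls have volume $V(t)$, so it is
$\HH^n$. Thus there are embeddings $\iota_i$ of an exhausting sequence of balls
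of $\HH^n$ into $M_i$, with $\iota_i^*g_i\to g_0$, such that
$\psi_i=\iota_i^{-1}\circ\sigma_i$ subconverges smoothly on compact sets to a map
$\psi\colon E_D\to\HH^n$ with $\psi^*g_0=g$.

Apply Lemma~\ref{l:isom} to $\psi\circ\Psi$. After composing the $\iota_i$ with an
isometry, we have $\dist(\psi(y),y)\to0$ at infinity. Since $g-g_0$ tends to zero
with all derivatives, $\psi$ is as close as we wish to the identity in $C^7$ on
$\{T\leq r\leq T+1\}$, if $T$ is large. Fix such a $T$. For large $i$ the same
holds for $\psi_i$.

Define $\tau_i$ to be $\iota_i$ on $\{r\leq T\}$ and $\sigma_i$ on
$\{r\geq T+1\}$. In between, put
$\tau_i(y)=\iota_i\bigl(\exp_y(\chi(r-T)\exp_y^{-1}\psi_i(y))\bigr)$, where $\chi$
is a fixed cutoff function rising from $0$ to $1$ inside $(0,1)$. This is the
required filling.
\end{proof}

\section{The main theorems}\label{s:proof}

We now put the two preceding sections together.

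\begin{proof}[Proof of Theorem~\ref{t:vol}]
Suppose the theorem fails for some $n$ and $V$. Then there are counterexamples
$f_i\colon M_i\to Z_i$ with $\inj(Z_i)\to\infty$. We orient $M_i$ so that the
degree $d_i$ is positive. Let $F_i$ and $\nu_i$ be the maps and defect measures of
Section~\ref{s:bar}. By~\eqref{eq:mass} we have $0<\nu_i(M_i)\leq V$. Let $\eps$
be the constant which Proposition~\ref{p:reg} assigns to our fixed $\eta$, and
consider the open set
$$
G_i=\{x\in M_i\ \vert\ \nu_i(B_1(x))<\eps\Vol B_1(x)\}\ .
$$
Proposition~\ref{p:reg} applies at every point of its closure.

We first show that the complement of $G_i$ is small in two senses. Choose a
maximal family of disjoint unit balls centred in $M_i\smallsetminus G_i$. Their
doubles cover this set, so the Bishop--Gromov inequality gives
\begin{equation}\label{eq:bad}
\Vol(M_i\smallsetminus G_i)\leq CV/\eps\ .
\end{equation}
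Moreover, every $x\in\partial G_i$ satisfies $\nu_i(B_1(x))\geq\eps v_0$. The unit
balls around the points of a maximal $\frac1{10}$--separated subset of
$\partial G_i$ have bounded overlap, so this subset has at most $CV/(\eps v_0)$
points. The map $F_i$ is $2$--Lipschitz on the $\frac1{10}$--balls around them.
Hence $F_i(\partial G_i)$ is contained in a bounded number of unit balls of $Z_i$.

Pass to a subsequence along which the number of these balls is constant, and the
distance between any two of them either stays bounded or tends to infinity. We
obtain a constant $D$ and points $z_i^1,\ldots,z_i^\ell\in Z_i$, possibly with
$\ell=0$, whose mutual distances tend to infinity, such that
$$
F_i(\partial G_i)\subset\bigcup_aB_D(z_i^a)\ .
$$
Choose $T_i\to\infty$ so that the balls $B_{T_i}(z_i^a)$ are embedded and
disjoint. Put
$$
Z_i^\circ=Z_i\smallsetminus\bigcup_a\bar B_D(z_i^a)\ ,\qquad
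G_i^\circ=G_i\cap F_i^{-1}(Z_i^\circ)\ .
$$

The map $F_i\colon G_i^\circ\to Z_i^\circ$ is a local diffeomorphism. It is proper,
because $F_i(\partial G_i)$ misses $Z_i^\circ$. Thus it is a finite covering of
the connected manifold $Z_i^\circ$. By~\eqref{eq:bad} and $|\Jac F_i|\leq1$, the
set $F_i(M_i\smallsetminus G_i)$ has bounded volume, whereas
$\Vol(Z_i^\circ)\to\infty$. So for large $i$ some point of $Z_i^\circ$ has all its
preimages in $G_i$. The Jacobian is positive at these preimages, and therefore
the covering has exactly $d_i$ sheets.

The annuli $B_{T_i}(z_i^a)\smallsetminus\bar B_D(z_i^a)$ are simply connected, so
the covering is trivial over them. Each sheet over such an annulus is an
embedding $\sigma\colon B_{T_i}\cap E_D\to M_i$ inverse to $F_i$. By
Proposition~\ref{p:reg}, the tensor $h=\sigma^*g_i-g_0$ has
$\|h\|_{C^5}\leq\eta$, is uniformly bounded in each $C^j$, and satisfies
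$\int|h|^2\leq CV$. For all large $i$, every one of these sheets is fillable.
Otherwise we could choose a non--fillable sheet for infinitely many $i$, in
contradiction to Proposition~\ref{p:fill}.

Fix such an $i$. Gluing a ball to each sheet extends $G_i^\circ\to Z_i^\circ$ to a
$d_i$--sheeted covering $Z_i'\to Z_i$. The inclusion of $G_i^\circ$, modified by
the fillings, defines a local diffeomorphism $\tau\colon Z_i'\to M_i$ with
$\|\tau^*g_i-g_0\|_{C^5}\leq\eta$. By Lemma~\ref{l:koiso}, applied to each
component of $Z_i'$, the metric $\tau^*g_i$ is isometric to $g_0$. As $\tau$ is
open and $Z_i'$ is compact, $\tau$ is surjective. Hence
$$
\Vol(M_i)\leq\Vol(Z_i',\tau^*g_i)=d_i\Vol(Z_i)\ .
$$
This contradicts $\nu_i(M_i)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $g$ be an Einstein metric on $M$. The fundamental group of $M$ surjects onto
a cocompact hyperbolic lattice, and so has exponential growth. Therefore the
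Einstein constant is negative, and we may assume that $g$ is normalized. The
Gauss--Bonnet and signature formulae give
$$
2e(M)\pm3\sigma(M)=\frac1{4\pi^2}\int_M\bigl(2|W_\pm|^2+6\bigr)\,dv_g\ ,
$$
and $\Vol(Z)=\frac{4\pi^2}3e(Z)$. Thus
$$
\Vol(M)\leq\frac{4\pi^2}3\Bigl(e(M)-\frac32|\sigma(M)|\Bigr)
\leq|d|\Vol(Z)+\frac{4\pi^2}3k\ ,
$$
and Theorem~\ref{t:vol} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:sum}]
Let $M$ be homotopy equivalent to $Z\# Y$. Collapsing $Y$ gives a map $M\to Z$ of
degree one. Since $\sigma(Z)=0$, we have
$$
e(M)-\tfrac32|\sigma(M)|=e(Z)+e(Y)-\tfrac32|\sigma(Y)|-2\ .
$$
If $M$ is Einstein and $\inj(Z)$ is large, then Theorem~\ref{t:main} shows that
the collapsing map is a homotopy equivalence. This forces $\pi_1(Y)=1$ and
$H_2(Y)=0$, so that $Y$ is a homotopy sphere.
\end{proof}

\section{Further examples}\label{s:ex}

Every closed hyperbolic manifold has a stably parallelizable finite cover, by the
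theorem of Deligne and Sullivan~\cite{Su}. We may therefore take $Z$ to be spin in
the following examples.

\begin{ex}
Fix $j\geq1$, and let $M=Z\# j(S^2\times S^2)$. This is a spin manifold of
signature zero with $e(M)=e(Z)+2j$. It has the same simplicial volume and the
same minimal volume entropy as $Z$, see~\cite{Gr,Ba}. Since $Z$ is Einstein, $M$
satisfies the Hitchin--Thorpe inequality, its refinements in~\cite{Gr,K2}, and
inequality~\eqref{eq:BCG}, all of them strictly. For $j\geq2$ its
Seiberg--Witten invariants vanish for both orientations. Nevertheless, if
$\inj(Z)$ is large, then no smooth structure on $M$ supports an Einstein metric.
The same applies to the non--spin manifolds
$Z\# j(\mathbb CP^2\#\overline{\mathbb CP^2})$.

In particular, there is no uniform number of stabilizations which makes every
closed $4$--manifold with $e>\frac32|\sigma|$ Einstein.
\end{ex}

\begin{ex}
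The Euler characteristic of $Y$ need not be bounded in Corollary~\ref{c:sum}. Let
$E(l)$ be the simply connected relatively minimal elliptic surface without
multiple fibres and with $e=12l$, and let $Y=E(l)\# j(S^2\times S^2)$. Then
$2e(Y)-3|\sigma(Y)|=4j$ for every $l$, and $Z\# Y$ satisfies~\eqref{eq:BCG}
strictly if $j\geq2$. For each $j$, a single hyperbolic manifold $Z$ makes the
manifolds $Z\# Y$ non--Einstein for all $l$ at once.
\end{ex}

In higher dimensions the topology gives no upper bound for the volume of an
Einstein metric. Theorem~\ref{t:vol} still restricts such metrics, and there it
depends on the smooth structure. Let $\Sigma_1,\ldots,\Sigma_N$ be pairwise
non--diffeomorphic exotic $n$--spheres, $n\geq5$. Farrell and Jones~\cite{FJ}
proved that if $Z$ is a stably parallelizable closed hyperbolic manifold, then
$Z,Z\#\Sigma_1,\ldots,Z\#\Sigma_N$ are homeomorphic and pairwise
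non--diffeomorphic. If $\inj(Z)$ is large, they all carry metrics of sectional
curvature arbitrarily close to $-1$. Applying Theorem~\ref{t:vol} to the
collapsing maps gives the following.

\begin{cor}\label{c:FJ}
For all $V,\delta>0$ there is a closed hyperbolic $n$--manifold $Z$ such that each
of the $N+1$ smooth structures $Z,Z\#\Sigma_1,\ldots,Z\#\Sigma_N$ supports a
metric with sectional curvatures in $(-1-\delta,-1+\delta)$, but only the first
supports a normalized Einstein metric of volume at most $\Vol(Z)+V$.
\end{cor}

\begin{rem}\label{r:FP}
The gap in Theorems~\ref{t:main} and~\ref{t:vol} is not proportional to the volume
of $Z$. Fine and Premoselli~\cite{FP} construct non--hyperbolic Einstein metrics
on $d$--fold cyclic covers $M_i$ of hyperbolic $4$--manifolds $Z_i$, branched
along totally geodesic surfaces $S_i$. Here $d\geq2$ is fixed, and both
$\inj(Z_i)$ and the normal injectivity radius of $S_i$ tend to infinity. The
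latter property implies that
$$
e(M_i)-d\,e(Z_i)=(d-1)\,|e(S_i)|=o(e(Z_i))\ .
$$
Thus the largest admissible $k$ in Theorem~\ref{t:main} tends to infinity with the
injectivity radius, but along this sequence it grows more slowly than $e(Z_i)$. We
do not know its true rate of growth.
\end{rem}

\begin{thebibliography}{99}

\bibitem{A} M.~T.~Anderson, \emph{Convergence and rigidity of manifolds under
Ricci curvature bounds}, Invent. Math. \textbf{102} (1990), 429--445.

\bibitem{Au} T.~Aubin, \emph{\'Equations diff\'erentielles non lin\'eaires et
probl\`eme de Yamabe concernant la courbure scalaire}, J. Math. Pures Appl.
\textbf{55} (1976), 269--296.

\bibitem{Ba} I.~K.~Babenko, \emph{Asymptotic invariants of smooth manifolds},
Russian Acad. Sci. Izv. Math. \textbf{41} (1993), 1--38.

\bibitem{BBCG} L.~Bessi\`eres, G.~Besson, G.~Courtois and S.~Gallot,
\emph{Differentiable rigidity under Ricci curvature lower bound}, Duke Math. J.
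\textbf{161} (2012), 29--67.

\bibitem{BCG} G.~Besson, G.~Courtois and S.~Gallot, \emph{Entropies et
rigidit\'es des espaces localement sym\'etriques de courbure strictement
n\'egative}, Geom. Funct. Anal. \textbf{5} (1995), 731--799.

\bibitem{BK} V.~Braungardt and D.~Kotschick, \emph{Einstein metrics and the number
of smooth structures on a four--manifold}, Topology \textbf{44} (2005), 641--659.

\bibitem{BL} K.~Broder and R.~A.~Lafuente, \emph{$T^2$--invariant Einstein metrics
on closed $4$--manifolds}, arXiv:2610.18219.

\bibitem{CC} J.~Cheeger and T.~H.~Colding, \emph{Lower bounds on Ricci curvature
and the almost rigidity of warped products}, Ann. of Math. \textbf{144} (1996),
189--237.

\bibitem{CN} J.~Cheeger and A.~Naber, \emph{Regularity of Einstein manifolds and
the codimension $4$ conjecture}, Ann. of Math. \textbf{182} (2015), 1093--1165.

\bibitem{CS} A.~C.-P.~Chu and D.~Stern, \emph{A variational construction for
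Einstein metrics on connected sums of $S^2\times S^2$}, arXiv:2610.29882.

\bibitem{Co} T.~H.~Colding, \emph{Ricci curvature and volume convergence}, Ann. of
Math. \textbf{145} (1997), 477--501.

\bibitem{DJ} S.~Dutta and M.~Javaheri, \emph{Rigidity of conformally compact
manifolds with the round sphere as the conformal infinity}, Adv. Math.
\textbf{224} (2010), 525--538.

\bibitem{FJ} F.~T.~Farrell and L.~E.~Jones, \emph{Negatively curved manifolds with
exotic smooth structures}, J. Amer. Math. Soc. \textbf{2} (1989), 899--908.

\bibitem{FP} J.~Fine and B.~Premoselli, \emph{Examples of compact Einstein
four--manifolds with negative curvature}, J. Amer. Math. Soc. \textbf{33} (2020),
991--1038.

\bibitem{Ga} L.~Garnett, \emph{Foliations, the ergodic theorem and Brownian
motion}, J. Funct. Anal. \textbf{51} (1983), 285--311.

\bibitem{GL} C.~R.~Graham and J.~M.~Lee, \emph{Einstein metrics with prescribed
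conformal infinity on the ball}, Adv. Math. \textbf{87} (1991), 186--225.

\bibitem{Gr} M.~Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES
\textbf{56} (1982), 5--99.

\bibitem{HJ} U.~Hamenst\"adt and F.~J\"ackel, \emph{Stability of Einstein metrics
and effective hyperbolization in large Hempel distance}, preprint, 2022.

\bibitem{Hi} N.~J.~Hitchin, \emph{Compact four--dimensional Einstein manifolds},
J. Differential Geom. \textbf{9} (1974), 435--441.

\bibitem{Koi} N.~Koiso, \emph{Non--deformability of Einstein metrics}, Osaka J.
Math. \textbf{15} (1978), 419--433.

\bibitem{K} D.~Kotschick, \emph{Einstein metrics and smooth structures}, Geom.
Topol. \textbf{2} (1998), 1--10.

\bibitem{K2} D.~Kotschick, \emph{Entropies, volumes, and Einstein metrics}, in
Global Differential Geometry, Springer, 2012, 39--54.

\bibitem{L} C.~LeBrun, \emph{Four--manifolds without Einstein metrics}, Math. Res.
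Lett. \textbf{3} (1996), 133--147.

\bibitem{L2} C.~LeBrun, \emph{An overview of Einstein $4$--manifolds},
arXiv:2609.03033.

\bibitem{LW} F.~Ledrappier and X.~Wang, \emph{An integral formula for the volume
entropy with applications to rigidity}, J. Differential Geom. \textbf{85} (2010),
461--477.

\bibitem{Lee} J.~M.~Lee, \emph{Fredholm operators and Einstein metrics on
conformally compact manifolds}, Mem. Amer. Math. Soc. \textbf{183} (2006),
no.~864.

\bibitem{LQS} G.~Li, J.~Qing and Y.~Shi, \emph{Gap phenomena and curvature
estimates for conformally compact Einstein manifolds}, Trans. Amer. Math. Soc.
\textbf{369} (2017), 4385--4413.

\bibitem{LiW} P.~Li and J.~Wang, \emph{Complete manifolds with positive spectrum,
II}, J. Differential Geom. \textbf{62} (2002), 143--162.

\bibitem{O} T.~Ozuch, \emph{Positive Einstein metrics on infinitely many
four--manifolds}, arXiv:2610.08052.

\bibitem{Q} J.~Qing, \emph{On the rigidity for conformally compact Einstein
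manifolds}, Int. Math. Res. Not. (2003), no.~21, 1141--1153.

\bibitem{S} A.~Sambusetti, \emph{An obstruction to the existence of Einstein
metrics on $4$--manifolds}, Math. Ann. \textbf{311} (1998), 533--547.

\bibitem{So} A.~Song, \emph{Entropy and stability of hyperbolic manifolds},
preprint, 2023.

\bibitem{Su} D.~Sullivan, \emph{Hyperbolic geometry and homeomorphisms}, in
Geometric Topology, Academic Press, 1979, 543--555.

\end{thebibliography}

\end{document}
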